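\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

{\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
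\newcommand{\bK}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\bet}{\beta^{(2)}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf A Grushko theorem for rigid C$^*$-tensor categories,\\[0.5ex] compact quantum groups and subfactors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every compact matrix quantum group is a free product of finitely many freely indecomposable ones, and that these factors are unique up to isomorphism and order. The same holds for finitely generated rigid C$^*$-tensor categories. In particular, free products can be cancelled. We deduce this from a finer result: up to Morita equivalence, such a category is assembled in a unique way from prime categories and free groups, along a finite graph that is itself an invariant. For an irreducible subfactor $N \subset M$, the graph is a tree carrying at most $\log_2 [M:N]$ primes. We classify, up to Morita equivalence, the free products of fusion categories and the Fuss-Catalan subfactors whose indices are at least $4$.
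\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The free product is one of the few constructions that apply to all kinds of quantum symmetries. It was introduced for compact quantum groups by Wang \cite{W95} and for subfactors by Bisch and Jones \cite{BJ97}. For discrete groups, the theorems of Grushko and Kurosh say that this construction can be undone in exactly one way: a finitely generated group is a free product of finitely many freely indecomposable groups, which are unique up to isomorphism and order (see \cite{LS77}). In \cite{W02}, explicit free product decompositions were found for the universal quantum groups $A_u(Q)$ and $B_u(Q)$. For an arbitrary compact matrix quantum group, the existence of a decomposition can be read off from the results on $L^2$-Betti numbers in \cite{PSV18,KRVV17}. To our knowledge, its uniqueness has remained open, as has the weaker question whether $\bG * \bK \cong \bH * \bK$ implies $\bG \cong \bH$. In this paper, we answer both questions positively. We also solve the corresponding problem for Morita equivalence, which is the natural relation in subfactor theory.

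Neither of the two classical ingredients survives in its usual form. The number of generators is not additive: if $x_1,\ldots,x_k$ are the basic irreducible objects of $k$ copies of the Fibonacci category, then the single irreducible object $x_1 \cdots x_k$ generates their free product. Also, a freely indecomposable quantum subgroup of a free product need not be cyclic or conjugate into a factor. This is shown by Banica's embedding of the dual of $U_N^+$ into the dual of $\T * O_N^+$, see \cite{B97}.

Our approach is to split all the categories in a Morita class simultaneously. These categories are the corners of one $2$-category $\fM$. Different corners of $\fM$ may split in different ways, and the same piece may be attached several times to the same corner. We record this by a \emph{free decomposition}, which has an underlying bipartite graph, and we call a category \emph{prime} when it is nontrivial and has only degenerate free decompositions. Our main results, Theorems \ref{thm.exist} and \ref{thm.unique}, say that for a finitely generated category, $\fM$ has a free decomposition into primes and free groups, and that its prime pieces are unique up to multiplication by invertible objects. Finite generation can be replaced by the assumption that the first $L^2$-Betti number is finite and that there is no nontrivial $\Z$-grading. We obtain the following consequences.

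{\bf Quantum groups and tensor categories.} Every compact matrix quantum group, and every finitely generated rigid C$^*$-tensor category, has a unique factorization into freely indecomposable factors (Theorem \ref{thm.factor}). In contrast with groups, the noncyclic factors are not unique up to conjugacy.

{\bf Morita equivalence.} A finitely generated category that is neither trivial nor prime has a finite \emph{core}, consisting of a graph, prime pieces and the ranks of some free groups. The core is a complete Morita invariant (Corollary \ref{cor.core}). For instance, two free products of at least two nontrivial fusion categories are Morita equivalent only when their factors are monoidally equivalent. The category $\Rep(U_N^+)$ is not prime, but it is not Morita equivalent to any nontrivial free product.

{\bf Subfactors.} For an irreducible subfactor $N \subset M$, the graph is a tree, no free groups occur, and there are at most $\log_2 [M:N]$ primes. This bound is sharp. The Morita class of a free composition of at least two Temperley-Lieb-Jones subfactors of index at least $4$ remembers the sequence of indices, up to reversal (Corollary \ref{cor.subfactor}).

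The closest earlier results are the following. Quantum subgroups of the dual of $U_N^+$ were classified by Freslon and Weber \cite{FW}, and those of free products of such duals by Hoshino and Kitamura \cite{HK}. Their results are quantum variants of Kurosh's theorem for these specific free products. The variant that we need is Lemma \ref{lem.elliptic}, and its proof follows the groupoid method of Higgins \cite{H71}. For ordinary free products, the first half of Lemma \ref{lem.attach} corresponds to the description of torsion by Arano and De Commer \cite{AD19} and by Freslon and Martos \cite{FM20}. The idea of bounding the size of a splitting by a von Neumann dimension is due to Linnell \cite{L83}. We implement it with the $L^2$-Betti numbers of Popa, Shlyakhtenko and Vaes \cite{PSV18}.

\section{Preliminaries}

\subsection{Systems and Morita equivalence}\label{sec.systems}

By a \emph{category}, we mean an essentially small rigid C$^*$-tensor category with irreducible unit, see \cite[Chapter 2]{NT13}. Subcategories are full and closed under tensor products, conjugates, direct sums and subobjects. Equivalences are unitary and monoidal. A category is \emph{trivial} if the unit is its only irreducible object, and \emph{pointed} if all its irreducible objects are invertible. Since $H^3(F,\T)=0$ for a free group $F$, a pointed category with group $F$ is equivalent to the category $\Hilb_F$ of finite dimensional $F$-graded Hilbert spaces.

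A \emph{system} $\fC$ is a rigid C$^*$-$2$-category with irreducible units, direct sums and subobjects. We call its $0$-cells \emph{corners}. For corners $a,b$, we denote by $\fC(a,b)$ the $1$-cells from $a$ to $b$, and by $\Irr(a,b)$ the set of isomorphism classes of irreducible ones. So, $\fC_a := \fC(a,a)$ is a category. All units are denoted by $\eps$. The product of $x \in \fC(a,b)$ and $y \in \fC(b,c)$ is written $xy \in \fC(a,c)$. We say that $\fC$ is \emph{connected} if all $\Irr(a,b)$ are nonempty. Two corners are \emph{equivalent} if they are joined by an invertible $1$-cell.

We write $x \prec y$ if every irreducible subobject of $x$ is a subobject of $y$. Besides Frobenius reciprocity, we constantly use that $uv \prec u x \bar x v$ for $x \neq 0$. The dimension $d$ is additive and multiplicative. An irreducible $x$ is either invertible, with $d(x)=1$, or satisfies $d(x)^2 \geq 2$. If $A$ is a set of irreducible $1$-cells, then $y \in A$ means that all irreducible subobjects of $y$ belong to $A$. We denote by $xAy$ the set of irreducible subobjects of the $1$-cells $xzy$, $z \in A$. We identify a subcategory with its set of irreducible objects.

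Two categories are \emph{Morita equivalent} if they are corners of the same connected system. We then also say that they are Morita equivalent to this system. We need the following standard description, see \cite{M03,NY18,CHJP22}. Fix a corner $a$ of a connected system $\fC$ and choose $x_b \in \Irr(a,b)$ for every corner $b$. Then $x_b \bar x_b$ is an irreducible Q-system in $\fC_a$, and $y \mapsto x_b y \bar x_c$ identifies $\fC$ with the system of bimodules over these Q-systems. Conversely, the bimodules over any family of irreducible Q-systems form a connected system. This has two consequences.
\begin{enumerate}
\item Any family of irreducible Q-systems in $\fC_a$ can be added to $\fC$ as new corners $b$. If they belong to a subcategory $\cD \subset \fC_a$, then the sets $\bar x_b \cD x_c$ form the system of their bimodules in $\cD$.
\item Given a category $\cC$, take all irreducible Q-systems in $\cC$ and keep one corner from each equivalence class, including the corner $\cC$. We denote the resulting system by $\fM(\cC)$. It only depends on the Morita class of $\cC$. Every connected system that is Morita equivalent to $\cC$ and has pairwise inequivalent corners is the restriction of $\fM(\cC)$ to a set of corners.
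\end{enumerate}

A \emph{grading} of a system by a group $\Lambda$ is a map $\deg$ from the irreducible $1$-cells to $\Lambda$ such that $\deg z = \deg x \, \deg y$ whenever $z \prec xy$.

\subsection{Free products and compact quantum groups}

A category is the \emph{free product} of its subcategories $\cC_i$ if the products $x_1 \cdots x_n$ of nontrivial irreducible objects $x_j \in \cC_{i_j}$, with $n \geq 0$ and $i_j \neq i_{j+1}$, are irreducible and list every irreducible object exactly once. A nontrivial category is \emph{freely indecomposable} if it is not the free product of two nontrivial subcategories.

We identify a compact quantum group $\bG$ with its Hopf $*$-algebra $\cO(\bG)$. It is a compact matrix quantum group when $\Rep(\bG)$ is finitely generated. We have $\cO(\bG) = \bigoplus_x \cO_x$, where $\cO_x$ is the space of coefficients of the irreducible representation $x$. If $xy$ is irreducible, multiplication is a bijection $\cO_x \otimes \cO_y \to \cO_{xy}$. Hopf $*$-subalgebras of $\cO(\bG)$ correspond to subcategories of $\Rep(\bG)$, and free product decompositions of $\bG$ correspond to free product decompositions of $\Rep(\bG)$, see \cite{W95}.

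From group theory, we use that subgroups of free groups are free, as well as Grushko's rank theorem: a free product of $n$ nontrivial groups cannot be generated by fewer than $n$ elements. Both can be found in \cite{LS77}.

\subsection{\boldmath $L^2$-Betti numbers}

In \cite[Section 7.2]{PSV18}, numbers $\bet_n(\cC) \in [0,\infty]$ are associated with a category $\cC$. We only use them when $\cC$ has countably many irreducible objects, and we put
$$\kappa(\cC) = \bet_1(\cC) - \bet_0(\cC) + 1 \; .$$

\begin{theorem}[{\cite[7.4, 8.5, 9.2, 9.5 and 9.9]{PSV18}}]\label{thm.PSV}
The $L^2$-Betti numbers are Morita invariant and have the following properties.
\begin{enumerate}
\item We have $\bet_0(\cC) = \bigl(\sum_{x \in \Irr(\cC)} d(x)^2\bigr)^{-1}$.
\item If $\cC_1,\cC_2$ are nontrivial, then $\kappa(\cC_1 * \cC_2) = \kappa(\cC_1) + \kappa(\cC_2)$.
\item We have $\bet_1(\cC)=0$ when $\cC$ is a fusion category, and when $\cC$ is the category of $M$-bimodules generated by a Temperley-Lieb-Jones (TLJ) subfactor $N \subset M$.
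\end{enumerate}
\end{theorem}

In particular, $\kappa(\cC) \geq 1/2$ for every nontrivial $\cC$. Equality forces $\cC$ to be pointed with group $\Z/2\Z$.

\section{Free decompositions}

\subsection{Definition and normal form}

Let $\fC$ be a connected system with set of corners $V$. Suppose that we are given a set $E$, whose elements we call \emph{ports}, a surjection $\pi : E \to V$, and subsets $\fA(e,f) \subset \Irr(\pi e,\pi f)$ satisfying
$$\eps \in \fA(e,e) \; , \qquad \overline{\fA(e,f)} = \fA(f,e) \; , \qquad xy \in \fA(e,h) \;\;\text{for all}\;\; x \in \fA(e,f), \; y \in \fA(f,h) \; .$$
Then $\fA$ is a system with set of corners $E$, and we write $\fA_e = \fA(e,e)$. Its connected components are called \emph{blocks}. A block is \emph{trivial} if $\fA_e$ is trivial for one, and hence for all, of its ports $e$. In a trivial block, each $\fA(e,f)$ consists of a single invertible $1$-cell.

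A \emph{letter} is a triple $(e,x,f)$ with $x \in \fA(e,f)$, other than the triples $(e,\eps,e)$. It starts at $e$ and ends at $f$, and it is a \emph{loop} if $e=f$. A \emph{word} is a sequence of letters $(e_j,x_j,f_j)$ with $\pi f_j = \pi e_{j+1}$. It is \emph{reduced} if $f_j \neq e_{j+1}$ for all $j$. There is an empty word at each corner. We use the same symbol for a word and for its product $x_1 \cdots x_n$ in $\fC$.

If $f_j = e_{j+1}$, we can decompose $x_j x_{j+1}$ into elements of $\fA(e_j,f_{j+1})$ and delete the triples that are not letters. Repeating this procedure, which we call \emph{reduction}, every word becomes a direct sum of reduced words.

\begin{definition}\label{def.free}
We say that $\fA$ is a \emph{free decomposition} of $\fC$ if the following two conditions hold.
\begin{itemize}
\item[(G)] Every irreducible $1$-cell of $\fC$ is contained in a word.
\item[(F)] No nonempty reduced word from a corner to itself contains $\eps$.
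\end{itemize}
\end{definition}

\begin{example}\label{ex.basic}
\begin{enumerate}
\item An ordinary free product is a free decomposition with one corner in which every block has one port.
\item Let $F$ be a nontrivial free group. For each element $t$ of a basis, take two ports $e_t,f_t$ and the trivial block with $\fA(e_t,f_t) = \{t\}$. This is a free decomposition of $\Hilb_F$.
\item By \cite{B97}, the irreducible representations of $U_N^+$, $N \geq 2$, are labeled by the words in $u,\bar u$. Cutting such a word between equal neighbors writes the representation as a tensor product of representations labeled by alternating words. This is a free decomposition with one corner and one block. The block has two ports $e,f$ and is generated by $u \in \fA(e,f)$. It is the TLJ system of index $N^2$.
\item A chain of irreducible finite index subfactors $P_0 \subset \cdots \subset P_k$ is a \emph{free composition} in the sense of \cite{BJ97} when the $k$ systems generated by the bimodules $x_j = {}_{P_{j-1}}L^2(P_j)_{P_j}$ are the blocks of a free decomposition of the system that they generate together.
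\end{enumerate}
\end{example}

For the rest of this subsection, we fix a free decomposition $\fA$ of $\fC$.

\begin{lemma}\label{lem.normal}
Taking products is a bijection from the reduced words from $a$ to $b$ onto $\Irr(a,b)$.
\end{lemma}
\begin{proof}
By (G) and reduction, it suffices to prove that $\dim \Hom(w,w') = \delta_{w,w'}$ for reduced words $w,w'$. We use induction on their length. If one of them is empty, or if they start at different ports, then $\bar w w'$ is reduced and we apply (F). Otherwise, write $w = xv$ and $w' = x'v'$ with $x \in \fA(e,f)$ and $x' \in \fA(e,f')$. Then $\bar x x'$ is a direct sum of letters $(f,z,f')$, together with one copy of $(f,\eps,f)$ if the first letters of $w$ and $w'$ agree. The words $\bar v z v'$ are reduced and do not contain $\eps$. So the dimension is zero if the first letters differ, and equals $\dim \Hom(v,v')$ if they agree.
\end{proof}

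The next result says that the blocks determine the system. The argument is the usual one for free products of planar algebras, going back to \cite{BJ97}.

\begin{proposition}\label{prop.determine}
Let $\fA'$ be a free decomposition of a system $\fC'$, with the same map $\pi : E \to V$. Every equivalence $\fA \to \fA'$ that fixes the ports extends to an equivalence $\fC \to \fC'$.
\end{proposition}
\begin{proof}
Consider the planar diagrams whose regions are labeled by corners, whose strings are labeled by letters and whose coupons, including cups and caps, are $2$-morphisms of $\fA$. Each diagram defines a morphism in $\fC$ between two words. The isometries that reduce a word are diagrams. By Lemma \ref{lem.normal}, the diagrams therefore span all morphism spaces between words.

Now take a closed diagram and an innermost connected component of it. Each side of a string carries a port. Because the coupons belong to $\fA$, this port is constant along the boundary of each face of the component. The component is thus a closed diagram in $\fA$ and can be replaced by its scalar value. By induction, the value of every closed diagram is determined by $\fA$. In particular, $\Tr(T^*T)$ is determined by $\fA$ for every linear combination $T$ of diagrams. So, applying the given equivalence to all strings and coupons yields well defined bijections between the morphism spaces. They respect composition, products and adjoints. By (G), they define an equivalence $\fC \to \fC'$.
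\end{proof}

\begin{lemma}\label{lem.malnormal}
Let $e$ be a port and $x \in \Irr(\pi e,b)$. Write $x = uw$, where $u \in \fA(e,e')$ is either a letter or the unit at $e$, and where $w$ is a reduced word that does not start at $e'$.
\begin{enumerate}
\item If $x \bar x \in \fA_e$, then $w$ is invertible.
\item If $\fA_e$ is nontrivial and $\bar x \fA_e x \subset \fA_f$ for a port $f$, then $x \in \fA(e,f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $\bar u \fA_e u = \fA_{e'}$, because $z \prec \bar u (u z \bar u) u$ for all $z \in \fA_{e'}$.

1.\ We have $w \bar w \prec \bar u x \bar x u \in \fA_{e'}$. Suppose that $w = w_1 \cdots w_n$ has a noninvertible letter $w_j$ and take a nontrivial irreducible $z \prec w_j \bar w_j$. Then $w_1 \cdots w_{j-1} z \bar w_{j-1} \cdots \bar w_1$ is a nonempty reduced word that is contained in $w \bar w$ and does not start at $e'$. This contradicts Lemma \ref{lem.normal}.

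2.\ Take a nontrivial irreducible $z \in \fA_{e'}$. The reduced word $\bar w z w$ belongs to $\fA_f$. By Lemma~\ref{lem.normal}, $w$ is empty and $e' = f$.
\end{proof}

The \emph{graph} $\cG$ of $\fA$ has the corners and the blocks as its vertices. Each port $e$ is an edge joining $\pi e$ to the block of $e$. By (G), $\cG$ is connected. A reduced word defines a walk in $\cG$ that backtracks exactly at its loops, and every walk between corners without backtracking comes from a reduced word. We denote by $k(\fA)$ the number of nontrivial blocks and by $b(\fA)$ the rank of the free group $\pi_1(\cG)$. The \emph{complexity} of $\fA$ is
$$c(\fA) = k(\fA) + 2 b(\fA) \in \{0,1,\ldots,\infty\} \; .$$
Reduction does not change the homotopy class of a walk. So, after collapsing a maximal subtree of $\cG$, we get a grading of $\fC$ by $\pi_1(\cG)$ whose restriction to each $\Irr(a,a)$ is surjective.

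We call a port $e$ \emph{full} if $\fA_e = \fC_{\pi e}$.

\begin{lemma}\label{lem.full}
If $c(\fA) \leq 1$, there is a full port.
\end{lemma}
\begin{proof}
The graph is a tree, and there is a port $e$ such that all blocks not containing $e$ are trivial. Take a reduced word from $\pi e$ to itself. Each excursion of its walk away from $\pi e$ backtracks at a farthest vertex, and this vertex must be the block of $e$. So each excursion is a loop at $e$. Being reduced, the word has at most one letter.
\end{proof}

\subsection{Adding corners and refining blocks}

\begin{lemma}\label{lem.attach}
Let $\fC$ be a connected system with corners $V \sqcup \{b\}$ and let $\fA$ be a free decomposition of its restriction to $V$.
\begin{enumerate}
\item There exist a port $e$ and an $x \in \Irr(\pi e,b)$ such that $x \bar x \in \fA_e$.
\item Given any such $e$ and $x$, we obtain a free decomposition of $\fC$ by adding one port $e_0$ over $b$, with $\fA(f,e_0) = \fA(f,e) x$ and $\fA_{e_0} = \bar x \fA_e x$.
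\end{enumerate}
\end{lemma}
\begin{proof}
1.\ For $a \in V$ and $x \in \Irr(a,b)$, denote by $L(x)$ the set of nonempty reduced words $w$ with $x \prec wx$. These are the nontrivial irreducible subobjects of $x \bar x$, so that $L(x)$ is finite. If $w,w' \in L(x)$ and $ww'$ is reduced, then $ww' \in L(x)$. Hence, each $w \in L(x)$ starts and ends at the same port, since otherwise all powers of $w$ would belong to $L(x)$. Considering the powers of $ww'$, we see that this port is the same for all elements of $L(x)$. We denote it by $e(x)$.

Let $n(x)$ be the maximal length of a word in $L(x)$, with $n(x)=0$ if $L(x) = \emptyset$. Choose $a$ and $x$ such that $n = n(x)$ is minimal. If $n \leq 1$, we are done. Assume that $n \geq 2$ and take $w_1 v w_n \in L(x)$ of length $n$, with first letter $w_1 \in \fA(e(x),f)$ and last letter $w_n \in \fA(f',e(x))$. There is an irreducible $y$ with $x \prec w_1 y$ and $y \prec v w_n x$. Then $y \prec v w_n w_1 y$, so that $y \prec vzy$ for some $z \in \fA(f',f)$.

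If $(f',z,f)$ were a letter, $vz$ would be an element of $L(y)$ that ends at $f$ and does not start at $f$. This is impossible. So, $f' = f$ and $z = \eps$. It follows that $v$ is nonempty, that $v \in L(y)$ and that $e(y) \neq f$. For every $v' \in L(y)$, the word $w_1 v' \bar w_1$ is then reduced and belongs to $L(x)$. Thus $n(y) \leq n-2$, contradicting the choice of $x$.

2.\ Because $x \bar x \in \fA_e$, the enlarged $\fA$ is a system. Condition (G) holds because $y \prec (y \bar x) x$ for all $y \in \Irr(a,b)$ and $y \prec \bar x (x y \bar x) x$ for all $y \in \Irr(b,b)$. As there is only one port over $b$, a reduced word cannot pass through $b$. So we only have to check (F) for a reduced word of length at least $2$ from $b$ to $b$. It has the form $\bar u v u'$ with $u \in \fA(f,e_0)$ and $u' \in \fA(f',e_0)$. Here $v$ is an old reduced word that does not start at $f$, and $f \neq f'$ if $v$ is empty. If $\eps \prec \bar u v u'$, then $v \prec u \bar u' \in \fA(f,f')$. This contradicts Lemma \ref{lem.normal}.
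\end{proof}

Conditions (G) and (F) pass to increasing unions. By transfinite induction, Lemma \ref{lem.attach} thus allows us to \emph{attach} any set of new corners. This only adds leaves to the graph and does not change the complexity.

\begin{lemma}\label{lem.refine}
Let $\fA$ be a free decomposition of $\fC$. Suppose that for each block, viewed as a connected system, we are given a free decomposition. Then their union $\fB$ is a free decomposition of $\fC$. If only one nontrivial block is changed, by a decomposition of complexity $c'$, then $c(\fB) = c(\fA) - 1 + c'$.
\end{lemma}
\begin{proof}
Condition (G) is clear. Cut a nonempty reduced $\fB$-word at the places where the two adjacent ports lie over different ports of $\fA$. By Lemma \ref{lem.normal}, each piece is a letter of $\fA$. We obtain a nonempty reduced $\fA$-word, and (F) follows. When one block is changed, the new graph is obtained by replacing its vertex with the graph of its decomposition and then contracting the old edges of this block. These edges form a disjoint union of stars. So the ranks of the fundamental groups add up.
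\end{proof}

\begin{remark}\label{rem.insert}
Let $e$ be a port in a nontrivial block of $\fA$. Let $\fK$ be any connected system that is Morita equivalent to $\fA_e$, with a free decomposition of complexity $c'$. The corners of $\fK$ are given by Q-systems in $\fA_e$. We add them to $\fC$ as in Section \ref{sec.systems} and attach them at $e$ by Lemma \ref{lem.attach}.2. The enlarged block then restricts to $\fK$ on the new ports. We extend the decomposition of $\fK$ to the entire block by attaching, and we apply Lemma \ref{lem.refine}. The result is a free decomposition of an enlargement of $\fC$, with complexity $c(\fA)-1+c'$.
\end{remark}

\subsection{Prime categories}

\begin{definition}\label{def.prime}
A nontrivial category $\cC$ is \emph{prime} if every free decomposition of every connected system Morita equivalent to $\cC$ has a full port. A block is prime if its categories $\fA_e$ are prime.
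\end{definition}

Primeness is Morita invariant. By Example \ref{ex.basic}.2, the category $\Hilb_F$ of a free group $F$ is not prime, and so has no prime subcategory.

\begin{lemma}\label{lem.elliptic}
Let $\fA$ be a free decomposition of $\fC$ and let $\cD \subset \fC_a$ be a prime subcategory. There exist a port $e$ and an $x \in \Irr(a,\pi e)$ such that $x \bar x \in \cD$ and $\bar x \cD x \subset \fA_e$.
\end{lemma}
\begin{proof}
Let $P$ be the set of irreducible $1$-cells $x$ starting at $a$ and satisfying $x \bar x \in \cD$. Call $x,y \in P$ equivalent if they end at the same corner and $x \bar y \in \cD$. This is an equivalence relation, and the set $\fD([x],[y]) := \bar x \cD y$ only depends on the classes of $x$ and $y$. We get a connected system $\fD$ with $\fD_{[\eps]} = \cD$. Note that $\eps \in \fD([x],[y])$ only if $[x]=[y]$. Indeed, we then have $x \prec zy$ for some $z \in \cD$, so that $x \bar y \prec z y \bar y \in \cD$.

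As ports over $[x]$, we take the pairs $([x],e)$ such that $x$ ends at $\pi e$. We put
$$\fA'\bigl(([x],e),([y],f)\bigr) = \fA(e,f) \cap \fD([x],[y]) \; .$$
By the last observation, letters of $\fA'$ give letters of $\fA$. So reduced words give reduced words, and $\fA'$ satisfies (F).

To prove (G), take a reduced $\fA$-word $w = w_1 w' \in \fD([x],[y])$ with first letter $w_1$. Choose an irreducible $v \prec x w_1$. Then $v \bar v \prec x w \bar w \bar x \in \cD$, so that $v \in P$. Since $w_1 \prec \bar x v$, we have $w_1 \in \fD([x],[v])$. Then also $w' \prec \bar w_1 w \in \fD([v],[y])$. Condition (G) follows by induction on the length of $w$.

Since $\cD$ is prime, $\fA'$ has a full port $([x],e)$. This means that $\bar x \cD x \subset \fA_e$.
\end{proof}

\section{Bounds on the complexity}

\begin{definition}
A category $\cC$ has \emph{bounded complexity} if there is a finite upper bound for the complexities of all free decompositions of all connected systems Morita equivalent to $\cC$.
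\end{definition}

Since corners can be attached, it suffices to consider systems having $\cC$ as a corner.

\begin{theorem}\label{thm.bounded}
A category $\cC$ has bounded complexity in each of the following cases.
\begin{enumerate}
\item $\cC$ is finitely generated.
\item $\Irr(\cC)$ is countable, $\bet_1(\cC) < \infty$ and $\cC$ has no nontrivial $\Z$-grading.
\end{enumerate}
\end{theorem}

The two cases are contained in the following two propositions.

\begin{proposition}\label{prop.generators}
Let $\fA$ be a free decomposition of $\fC$. Assume that the restriction of $\fC$ to a nonempty finite set of corners $V_0$ is generated by a finite set $S$ of irreducible $1$-cells. Put $r = |S| - |V_0| + 1$. Then,
$$b(\fA) \leq r \quad\text{and}\quad k(\fA) \leq r + \sum_{x \in S} \log_2 d(x)^2 \; .$$
\end{proposition}
\begin{proof}
Fix $a \in V_0$. For any grading of the restriction of $\fC$ to $V_0$, the group $\deg(\Irr(a,a))$ is a quotient of the fundamental group of the connected graph with vertices $V_0$ and edges $S$. It is thus generated by $r$ elements. Applying this to the grading by $\pi_1(\cG)$, we get that $b(\fA) \leq r$.

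Write the elements of $S$ as reduced words. Let $\fA^0 \subset \fA$ be the smallest system on $E$ containing their letters. By reduction, the reduced word of every element of $\Irr(a',a'')$, with $a',a'' \in V_0$, has all its letters in $\fA^0$.

For every nontrivial block $i$, choose a shortest walk in $\cG$ from $a$ to $i$ and denote by $e_i$ its last edge. The preceding part of the walk comes from a reduced word $w_i$ whose letters belong to blocks that are closer to $a$. For every nontrivial irreducible $z \in \fA_{e_i}$, the word $w_i z \bar w_i$ is reduced. So, $\fA_{e_i}$ and the letters of $w_i$ belong to $\fA^0$.

A noninvertible letter has squared dimension at least $2$. Therefore, at most $\sum_{x \in S} \log_2 d(x)^2$ blocks contain a noninvertible letter of an element of $S$. Let $I$ be the set of the remaining nontrivial blocks. We prove that $|I| \leq r$.

For $i \in I$, the part of $\fA^0$ in the block $i$ consists of invertible $1$-cells and so is a groupoid. Its isotropy group at $e_i$ is the nontrivial group $\Lambda_i = \Irr(\fA_{e_i})$. Choose a homomorphism from this groupoid to $\Lambda_i$ that is the identity on $\Lambda_i$. Give trivial degree to all other letters of $\fA^0$ and extend the degree multiplicatively to words. Reduction preserves the degree. We thus get a grading of the restriction of $\fC$ to $V_0$ by the free product $\Lambda$ of the groups $\Lambda_i$, $i \in I$. The group $\deg(\Irr(a,a))$ contains $\deg(w_i) \Lambda_i \deg(w_i)^{-1}$ for all $i \in I$. By induction on the distance from $a$ to $i$, it contains every $\Lambda_i$. So $\Lambda$ is generated by $r$ elements, and Grushko's rank theorem gives $|I| \leq r$.
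\end{proof}

\begin{proposition}\label{prop.betti}
Let $\fA$ be a free decomposition of a connected system having $\cC$ as a corner, with $\Irr(\cC)$ countable. If $\cC$ has no nontrivial $\Z$-grading, the graph $\cG$ is a tree. If $\cG$ is a tree, then $k(\fA) \leq 2\kappa(\cC)$. If moreover $k(\fA)$ is finite, then $\kappa(\cC) = \sum_i \kappa(\fA_{e_i})$, where we choose one port $e_i$ in each nontrivial block $i$.
\end{proposition}
\begin{proof}
The first statement follows from the grading by $\pi_1(\cG)$. Assume that $\cG$ is a tree and that we are given $n \geq 1$ nontrivial blocks. We prove by induction that $\kappa(\cC) \geq n/2$. For $n=1$, this holds because $\cC$ is nontrivial. If $n \geq 2$, write $\cG$ as the union of two subtrees that meet in a single corner $a$ and that both contain one of the given blocks. The reduced words with letters in the $j$-th subtree form a connected system $\fC^j$, with a free decomposition whose graph is this subtree. Cutting reduced words at $a$, we see that $\fC_a = \fC^1_a * \fC^2_a$. By Theorem \ref{thm.PSV}, we have $\kappa(\cC) = \kappa(\fC^1_a) + \kappa(\fC^2_a)$, and the induction hypothesis applies to both terms. The last formula follows by the same induction, starting from Lemma \ref{lem.full}.
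\end{proof}

\section{Existence and uniqueness of the prime decomposition}

Throughout this section, we fix a category $\cC$ and we write $\fM = \fM(\cC)$.

\begin{definition}\label{def.primedec}
A \emph{prime decomposition} of $\cC$ is a free decomposition $\fA$ of $\fM$ of the following form.
\begin{enumerate}
\item Over every corner $a$, there is one distinguished port. It forms a block by itself, and its category is pointed, with a possibly trivial free group $F_a$.
\item All other blocks are prime, and all their invertible letters are loops. We call their ports the \emph{prime ports}.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm.exist}
If $\cC$ has bounded complexity, then $\cC$ has a prime decomposition. The number of prime blocks, the number of corners with more than one prime port, and $\sum_a \rank F_a$ are all finite.
\end{theorem}

\begin{theorem}\label{thm.unique}
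Let $\fA$ and $\fB$ be two prime decompositions of $\cC$, with free groups $F_a$ and $F'_a$. There exist a bijection $e \mapsto e'$ between their prime ports, with $\pi e' = \pi e$, and invertible objects $g_e \in \fM_{\pi e}$ such that
\begin{equation}\label{eq.unique}
\fB(e',f') = \bar g_e \, \fA(e,f) \, g_f \quad\text{for all prime ports $e,f$.}
\end{equation}
Moreover, $F_a \cong F'_a$ for every corner $a$.
\end{theorem}

Before proving Theorem \ref{thm.exist}, we isolate its last step, which will be used again.

\begin{lemma}\label{lem.complete}
Let $\fA$ be a free decomposition of a connected system Morita equivalent to $\cC$. If $\fA$ satisfies conditions 1 and 2 of Definition \ref{def.primedec}, then it extends to a prime decomposition by attaching corners $b$, with $F_b$ trivial, to the prime blocks.
\end{lemma}
\begin{proof}
All letters of an invertible reduced word are invertible, and hence are loops. So the corners are pairwise inequivalent and the system is a restriction of $\fM$. Attach the remaining corners one by one. Each of them is attached through a noninvertible $x$ with $x \bar x \in \fA_e$. If $e$ were a distinguished port, the irreducible subobjects of $x \bar x$ would form the nontrivial finite subgroup $\{g \mid gx \cong x\}$ of a free group. So $e$ is a prime port. Finally, add a distinguished port with trivial group over each new corner.
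\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.exist}]
Among the connected systems $\fC$ having $\cC$ as a corner, choose one with a free decomposition $\fA$ of maximal complexity. Suppose that a nontrivial block is not prime. By Lemma \ref{lem.full}, it is Morita equivalent to a system with a free decomposition of complexity at least $2$. Remark \ref{rem.insert} then contradicts the maximality. So all nontrivial blocks are prime.

{\bf Step 1: invertible letters between distinct ports.} In a prime block, choose one representative in each class of ports joined by invertible elements of $\fA$. For every other port $f$, choose an invertible $t_f \in \fA(e,f)$, where $e$ is the representative of $f$. The restriction of the block to the representatives, together with the trivial blocks with two ports generated by the $t_f$, is a free decomposition of the block. Indeed, (G) is clear, and a nonempty reduced word from a corner of the block to itself has the form $z$ or $\bar t_f z t_f$ for a loop $z$. By Lemma \ref{lem.refine}, we may thus assume that all invertible letters of the prime blocks are loops.

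{\bf Step 2: equivalent corners.} The reduced words with all their letters in trivial blocks form a groupoid $\cF$ on the set of corners. It is the fundamental groupoid of a subgraph of $\cG$, so that the groups $\cF(a,a)$ are free. If $a$ and $b$ are equivalent corners, then $\cF(a,b) \neq \emptyset$: take an invertible reduced word from $a$ to $b$ and delete its loops.

Choose a representative $\rho(b)$ in the equivalence class of each corner $b$, and choose $s_b \in \cF(\rho(b),b)$, with $s_b = \eps$ if $\rho(b)=b$. We define a decomposition of the restriction of $\fC$ to the representatives. We move each port $e$ of a prime block to the corner $\rho(\pi e)$ and replace $\fA(e,f)$ by $s_{\pi e} \fA(e,f) \bar s_{\pi f}$. We discard the trivial blocks and add, over each representative $a$, a distinguished port with group $F_a = \cF(a,a)$.

Condition (G) follows by inserting $\bar s_b s_b$ between the letters of an old word. To check (F), expand a nonempty new reduced word into old letters. Two successive letters of prime blocks are separated by an element $\bar s_b h s_{b'} \in \cF$, where $h \in F_a$ is trivial when the two new letters are adjacent. This element is the empty word only if $b=b'$ and $h$ is trivial, and in that case the two adjacent ports are distinct. So we obtain a nonempty old reduced word, and (F) holds.

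By Lemma \ref{lem.complete}, we have found a prime decomposition. Denote by $k$ the number of its prime blocks and by $b$ the rank of the fundamental group of its graph. Refining the groups $F_a$ as in Example \ref{ex.basic}.2 gives a decomposition of complexity $k + 2b + 2\sum_a \rank F_a$, which is therefore finite. Since $k$ and $b$ are finite, only finitely many corners have more than one prime port.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.unique}]
Fix a prime port $e$ of $\fA$. By Lemma \ref{lem.elliptic}, there are a port $p$ of $\fB$ and an irreducible $x$ with $x \bar x \in \fA_e$ and $\bar x \fA_e x \subset \fB_p$. The category $\bar x \fA_e x$ is Morita equivalent to $\fA_e$ and thus prime. So $p$ is a prime port. Applying Lemma \ref{lem.elliptic} again, we find a port $f$ of $\fA$ and an irreducible $y$ with $\bar y \fB_p y \subset \fA_f$. Every irreducible $z \prec xy$ then satisfies $\bar z \fA_e z \subset \fA_f$. By Lemma \ref{lem.malnormal}.2, we get that $xy \in \fA(e,f)$. It follows that
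$$x \fB_p \bar x \subset (xy)(\bar y \fB_p y)(\bar y \bar x) \subset \fA_e \; .$$
Since $\bar x x \in \fB_p$, Lemma \ref{lem.malnormal}.1 gives $\bar x = u \bar g_e$, with $u \in \fB(p,e')$ for some port $e'$ and with $g_e$ invertible. The corners of $\fM$ are pairwise inequivalent, so that $\pi e' = \pi e$. Using that $\bar u \fB_p u = \fB_{e'}$, the inclusions $\bar x \fA_e x \subset \fB_p$ and $x \fB_p \bar x \subset \fA_e$ give
$$\fB_{e'} = \bar g_e \fA_e g_e \; .$$

The port $e'$ is uniquely determined by this property. Indeed, if $\fB_{e''} = \bar g \fB_{e'} g$ with $g$ invertible, then $g \in \fB(e',e'')$ by Lemma \ref{lem.malnormal}.2, so that $e''=e'$. By symmetry, $e \mapsto e'$ is a bijection. When $x \in \fA(e,f)$, the $1$-cell $z = \bar g_e x g_f$ satisfies $\bar z \fB_{e'} z \subset \fB_{f'}$ and thus belongs to $\fB(e',f')$, again by Lemma~\ref{lem.malnormal}.2. By symmetry, \eqref{eq.unique} holds.

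Finally, denote by $G_a$ the group of invertible objects of $\fM_a$, and by $G_e$ that of $\fA_e$. As all invertible letters are loops, Lemma \ref{lem.normal} says that $G_a$ is the free product of $F_a$ and the groups $G_e$, where $e$ runs through the prime ports over $a$. So $F_a$ is the quotient of $G_a$ by the normal closure of these $G_e$. By \eqref{eq.unique}, this normal closure is the same for $\fA$ and $\fB$.
\end{proof}

Let $\cC$ be a category of bounded complexity that is neither trivial nor prime. Call a corner $a$ \emph{essential} if it has at least two prime ports, or if $F_a$ is nontrivial. The \emph{core} of $\cC$ consists of the finite set of essential corners, their numbers $\rank F_a$, the finite set of prime ports over them together with the map $\pi$, and the restriction of $\fA$ to these ports. An isomorphism of cores consists of compatible bijections of the corners and of the ports, preserving the ranks, and an equivalence of the restricted systems.

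\begin{corollary}\label{cor.core}
Two categories of bounded complexity that are neither trivial nor prime are Morita equivalent if and only if their cores are isomorphic.
\end{corollary}
\begin{proof}
By Theorem \ref{thm.unique}, the core only depends on $\fM$. Conversely, there is at least one essential corner, since otherwise Lemma \ref{lem.full} would make the category trivial or prime. A reduced word cannot pass through a corner that is not essential. So the prime decomposition restricts to a free decomposition on the essential corners. By Proposition \ref{prop.determine}, the core determines this restriction of $\fM$, and hence the Morita class.
\end{proof}

\section{Unique factorization of tensor categories and quantum groups}

\begin{theorem}\label{thm.factor}
\begin{enumerate}
\item Every category $\cC$ of bounded complexity, and in particular every finitely generated category, is a free product of finitely many freely indecomposable categories. These are unique up to equivalence and order.
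\item Every compact quantum group $\bG$ such that $\Rep(\bG)$ has bounded complexity, and in particular every compact matrix quantum group, is a free product of finitely many freely indecomposable compact quantum groups. These are unique up to isomorphism and order.
\end{enumerate}
\end{theorem}

We first describe the factors. Take a prime decomposition of $\cC$ and let $a$ be the corner with $\fM_a = \cC$. Remove the vertex $a$ from the graph. We call the resulting components, other than the block of $F_a$, the \emph{branches} at $a$. For a branch $\gamma$, let $\cC_\gamma \subset \cC$ be the subcategory of reduced words from $a$ to $a$ with all their letters in $\gamma$. It contains a prime category and so is nontrivial. Cutting reduced words at $a$, we get that
\begin{equation}\label{eq.branches}
\cC = \Hilb_{F_a} * \, \bigl( \ast_\gamma \, \cC_\gamma \bigr) \; .
\end{equation}
The following proof shows that the factors in Theorem \ref{thm.factor} are the categories $\cC_\gamma$, together with $\rank F_a$ copies of $\Hilb_\Z$.

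\begin{proof}[Proof of Theorem \ref{thm.factor}]
We prove both statements at once, putting $\cC = \Rep(\bG)$ in the second case. The number of nontrivial factors in a free product decomposition of $\cC$ is bounded. When it is maximal, all factors are freely indecomposable. This proves the existence.

Let $\cC = \cC_1 * \cdots * \cC_n$ be any decomposition into freely indecomposable factors. By Remark~\ref{rem.insert}, each $\cC_i$ has bounded complexity and thus a prime decomposition. Apply \eqref{eq.branches} to $\cC_i$. Either there is no branch and $\cC_i \cong \Hilb_\Z$, or there is exactly one branch and the free group at the corner $\cC_i$ is trivial.

Using Lemma \ref{lem.attach}.2, we enlarge the block $\cC_i$ to $\fM(\cC_i)$, and we refine it by its prime decomposition. We merge the $n$ distinguished ports over $a$ into one, whose group is the free product of their groups. This preserves (F), because a reduced word for the merged decomposition expands to a reduced word. By Lemma \ref{lem.complete}, we obtain a prime decomposition of $\cC$. By construction, the list $\cC_1,\ldots,\cC_n$ consists of its categories $\cC_\gamma$ and of $\rank F_a$ copies of $\Hilb_\Z$. In the quantum group case, each copy of $\Hilb_\Z$ corresponds to the circle group.

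It remains to compare two prime decompositions $\fA$ and $\fB$. Theorem \ref{thm.unique} identifies their branches and the ranks of their free groups. Fix a branch $\gamma$, with categories $\cC_\gamma$ and $\cC'_\gamma$. For ports $e,f$ of $\gamma$ over $a$, define $\fN(e,f)$ as the set of reduced $\fA$-words that start at $e$, end at $f$ and do not pass through $a$ in between, together with $\eps$ if $e=f$. If a word with these three properties is not reduced, then its reduction belongs to $\fN(e,f)$. It follows that $\fN$ is a system. By Lemma \ref{lem.normal}, it is a free decomposition of $\cC_\gamma$ with a single corner. Define $\fN'$ in the same way from $\fB$. We claim that
\begin{equation}\label{eq.N}
\fN'(e',f') = \bar g_e \, \fN(e,f) \, g_f \; .
\end{equation}
Indeed, by \eqref{eq.unique}, a nonempty word in $\fN'(e',f')$ has the form $\bar g_e w g_f$, where $w$ is a product of letters of $\fA$ and of invertible objects at intermediate corners $b \neq a$. These invertible objects are products of loops of $\fA$ over $b$. So, $w$ is an $\fA$-word from $e$ to $f$ that does not pass through $a$, and hence $w \in \fN(e,f)$. The other inclusion follows by symmetry.

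By \eqref{eq.N}, the maps $x \mapsto \bar g_e x g_f$ define an equivalence $\fN \to \fN'$. Proposition \ref{prop.determine} gives $\cC_\gamma \cong \cC'_\gamma$, and 1 is proved.

When $\cC = \Rep(\bG)$, the $g_e$ are group-like unitaries in $\cO(\bG)$. For a coefficient $c$ of a representation in $\fN(e,f)$, put $\theta_{ef}(c) = g_e^* c g_f$. These maps preserve the comultiplication and satisfy
\begin{equation}\label{eq.theta}
\theta_{ef}(c) \, \theta_{fh}(c') = \theta_{eh}(cc') \; , \qquad \theta_{ee}(1) = 1 \; , \qquad \theta_{ef}(c)^* = \theta_{fe}(c^*) \; .
\end{equation}
The Hopf $*$-subalgebra corresponding to $\cC_\gamma$ is the direct sum of the spaces $\cO_{x_1} \otimes \cdots \otimes \cO_{x_m}$, taken over all reduced $\fN$-words with letters $(e_j,x_j,f_j)$. Define
$$\theta(c_1 \cdots c_m) = \theta_{e_1 f_1}(c_1) \cdots \theta_{e_m f_m}(c_m) \quad\text{for}\;\; c_j \in \cO_{x_j} \; .$$
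By \eqref{eq.N}, $\theta$ is a linear bijection onto the Hopf $*$-subalgebra corresponding to $\cC'_\gamma$. Products are computed by concatenation and reduction. So by \eqref{eq.theta}, $\theta$ is an isomorphism of Hopf $*$-algebras, and 2 is proved.
\end{proof}

Comparing the lists of factors, and using Proposition \ref{prop.determine} for categories, we get the following.

\begin{corollary}
Let $\bG,\bH,\bK$ be compact matrix quantum groups. If $\bG * \bK \cong \bH * \bK$, or if $\bG^{*n} \cong \bH^{*n}$ for some $n \geq 1$, then $\bG \cong \bH$. The same holds for finitely generated categories, and so for monoidal equivalence of compact matrix quantum groups.
\end{corollary}

\begin{remark}
In \eqref{eq.N}, the invertible object $g_e$ depends on the port. This is why the factors need not be conjugate. If $z$ is the generating character of $\T$, then $zu$ generates a free factor of $\T * U_N^+$ that is isomorphic with $U_N^+$. It is not conjugate to the given copy of $U_N^+$ by a group-like element, because $zu$ has degree one in $z$.
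\end{remark}

\section{Examples and applications}

\subsection{A criterion for primeness}

\begin{proposition}\label{prop.criterion}
Let $\cC$ be a nontrivial category with $\Irr(\cC)$ countable, without nontrivial $\Z$-grading and with $\bet_1(\cC)=0$. If $\Irr(\cC)$ is finite, or if $d$ is unbounded on $\Irr(\cC)$, then $\cC$ is prime. In particular, all nontrivial fusion categories and all TLJ categories of index at least $4$ are prime.
\end{proposition}
\begin{proof}
Suppose that a system Morita equivalent to $\cC$ has a free decomposition without full port. By Lemma \ref{lem.full}, its complexity is at least $2$. Attach $\cC$ as a corner. Since $\kappa(\cC) \leq 1$, it follows from Proposition \ref{prop.betti} that the graph is a tree with exactly two nontrivial blocks, and that both have $\kappa = 1/2$. So all loops are invertible.

Take a corner $a$ on the segment between these two blocks. The walk of a reduced word from $a$ to $a$ stays on this segment. Its letters are thus loops or belong to trivial blocks. So the category at $a$ is pointed, and it is infinite. Then $\Irr(\cC)$ is infinite as well. If $x$ is an irreducible $1$-cell from the corner $\cC$ to $a$, every irreducible object of $\cC$ is contained in some $x g \bar x$ with $g$ invertible. So $d \leq d(x)^2$ on $\Irr(\cC)$, which is a contradiction.

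The last statement follows from Theorem \ref{thm.PSV}. Note that a TLJ category of index at least $4$ is generated by an irreducible $x$ with $x \prec xx$, and so has no nontrivial grading.
\end{proof}

\subsection{Free products up to Morita equivalence}

\begin{corollary}
Let $\cC_1,\ldots,\cC_k$ and $\cD_1,\ldots,\cD_l$ be prime categories, with $k \geq 2$. Then $\cC_1 * \cdots * \cC_k$ and $\cD_1 * \cdots * \cD_l$ are Morita equivalent if and only if $k=l$ and, after reordering, $\cC_i$ is equivalent to $\cD_i$ for all $i$.
\end{corollary}
\begin{proof}
Add a trivial distinguished port to each of the two free products and extend them to prime decompositions by Lemma \ref{lem.complete}. If they are Morita equivalent, Theorem \ref{thm.unique} gives $k=l$. In both decompositions, the original corner is then the only one with more than one prime port. So these corners agree, and \eqref{eq.unique} matches the factors. The converse follows from Proposition \ref{prop.determine}.
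\end{proof}

For instance, $\Hilb_{S_3}$ and $\Rep(S_3)$ are Morita equivalent, but their free products with $\Hilb_{\Z/2\Z}$ are not.

\begin{corollary}
For $N \geq 2$, the category $\Rep(U_N^+)$ is not prime, but every category in its Morita class is freely indecomposable.
\end{corollary}
\begin{proof}
The decomposition of Example \ref{ex.basic}.3 has no full port. Its block is prime by Proposition~\ref{prop.criterion} and has no invertible letters. By Lemma \ref{lem.complete}, it extends to a prime decomposition with one prime block and with trivial free groups. There is exactly one branch at every corner. By the description of the factors following \eqref{eq.branches}, every corner is freely indecomposable.
\end{proof}

\subsection{Subfactors}

The category of a finite index subfactor $N \subset M$ is the category of $N$-bimodules generated by $L^2(M)$. We say that two subfactors are Morita equivalent if their categories are.

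\begin{corollary}\label{cor.subfactor}
\begin{enumerate}
\item Let $N \subset M$ be an irreducible finite index subfactor. In the prime decomposition of its category, the graph is a tree, all $F_a$ are trivial and the number $k$ of prime blocks satisfies $2^k \leq [M:N]$. Equality holds for the free composition of $k$ subfactors of index $2$.
\item Consider two Fuss-Catalan subfactors, given as the free compositions of TLJ subfactors with indices $(\lambda_1,\ldots,\lambda_k)$ and $(\mu_1,\ldots,\mu_l)$. Assume that $k \geq 2$ and that all indices are at least $4$. They are Morita equivalent if and only if the two sequences agree up to reversal.
\end{enumerate}
\end{corollary}
\begin{proof}
1.\ Refine the groups $F_a$ as in Example \ref{ex.basic}.2 and attach $N$ and $M$ as two new corners. On these corners, the system is generated by the irreducible bimodule $x = {}_N L^2(M)_M$, with $d(x)^2 = [M:N]$. Now apply Proposition \ref{prop.generators}, with $r=0$.

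Let $P_0 \subset \cdots \subset P_k$ be a free composition as in Example \ref{ex.basic}.4 and put $x = x_1 \cdots x_k$. Every product of the $x_j$ and $\bar x_j$ from $P_0$ to $P_0$ is contained in a power of $x \bar x$. So the category of $P_0 \subset P_k$ is the entire corner at $P_0$. Assume that each $P_{j-1} \subset P_j$ has index $2$, or is TLJ of index at least $4$. Then its block is prime by Proposition \ref{prop.criterion} and has no invertible letter between its two ports. By Lemma \ref{lem.complete}, these $k$ blocks give the prime decomposition. This proves the statement about equality.

2.\ By the previous paragraph, the graph of the first core is a path on which the $k$ blocks alternate with the essential corners $P_1,\ldots,P_{k-1}$. The category at a port of the $j$-th block determines $\lambda_j$, since the smallest dimension of its nontrivial irreducible objects is $\lambda_j - 1$. An isomorphism of cores preserves or reverses the path. Conversely, the TLJ system only depends on its index and is symmetric in its two corners. We conclude by Corollary \ref{cor.core}.
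\end{proof}

\end{document}
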